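# On Positively Curved Surfaces Spanning a Closed Curve in Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed curves in $\mathbb R^3$ bound an immersed surface of positive Gauss curvature. This question goes back to Rosenberg and Yau. Earlier work gave necessary conditions and sufficient conditions, but no characterization. For every smooth closed curve, we prove that the deformation classes of such surfaces correspond bijectively to certain partitions of the curve into contact sets of tangent planes. Disks correspond to the non-crossing partitions. For a generic curve the criterion is finite, and a short recursion decides whether a disk exists. For every trigonometric polynomial curve with rational coefficients, the number of classes is computable.

## 1 Introduction

Plateau's problem for surfaces of constant positive Gauss curvature was solved by Guan and Spruck [11] and by Trudinger and Wang [19] under one hypothesis: the given curve must already bound some positively curved surface. Which curves do so is an older question. Rosenberg [14] raised it and noted that the curve can have no inflection point, and that its self-linking number vanishes if the surface is embedded. Yau [20, Problem 26] asked a version in which the metric on the disk is also prescribed. Gluck and Pan [9] showed that Rosenberg's conditions are not sufficient. Ghomi proved that strict convexity of the curve is sufficient [7], and that the boundary of a positively curved disk has at least four points of zero torsion [8]. Alexander, Ghomi and Wong [1] proved that an embedded curve admits only finitely many topological types. To our knowledge, no condition on the curve was known to be both necessary and sufficient.

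Here, we give such a condition for all smooth closed curves, and we classify the spanning surfaces up to deformation. Our surfaces are immersed, and their metric is not prescribed.

The planar counterpart is to recognize the boundaries of immersed disks, called self-overlapping curves [3, 17, 18]. Fasy, Karakoç and Wenk [6] used these curves to describe minimum-area homotopies; see also [4]. Their key idea is that an extremal filling cuts the curve along a non-crossing family of anchor points. A search over fillings then becomes a search over decompositions of the curve, which can be done by recursion on subcurves. Our decompositions in space are similar, with tangent planes in place of crossing points. We push every tangent plane of a spanning surface inward until the cap that it cuts off reaches the boundary. The resulting contact sets decompose the curve.

These maximal caps were studied by Ghomi [8], who proved their nesting property and a Bose-type counting formula for disks. They are analogous to the maximal balls of Kulkarni and Pinkall [12]. In the same direction, Guan and Spruck [11] obtain a flat spanning surface from a positively curved one. Our contribution is the converse. We isolate two axioms that refer only to the curve, and we show that every decomposition satisfying them comes from exactly one deformation class of surfaces.

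## 2 Preliminaries

In this section, we fix notation for curves and surfaces and recall support functions. Smooth means $C^\infty$.

### 2.1 Spanning Surfaces

Let $S$ be an oriented circle and let $\Gamma:S\to\mathbb R^3$ be a smooth immersion. Consider a smooth immersion $f:M\to\mathbb R^3$ of a compact connected surface with $\partial M=S$ and $f|_S=\Gamma$, whose Gauss curvature is positive everywhere, including on $S$. Its *outer normal* $n(x)$ is the unit normal for which $x$ is a local maximum of $\langle f,n(x)\rangle$. This normal orients $M$, and $n:M\to\mathbb S^2$ is an orientation-preserving immersion.

We call $f$ a *spanning surface* of $\Gamma$ if it induces the given orientation of $S$. Otherwise, $f$ is a spanning surface of the reversed curve. Two spanning surfaces are *equivalent* if, after a diffeomorphism that is the identity on $S$, they are joined by a smooth family of spanning surfaces.

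A spanning surface satisfies $\langle\Gamma'',n\rangle<0$ on $S$. We therefore assume throughout that $\Gamma$ has curvature $\kappa>0$. Let $T,N,B$ be the Frenet frame and $\tau$ the torsion; primes denote derivatives in arc length. Set
$$\nu(t,\varphi)=\cos\varphi\,B(t)-\sin\varphi\,N(t),\qquad \eta(t,\varphi)=\nu(t,\varphi)\times T(t).$$
Then
$$\langle\Gamma''(t),\nu(t,\varphi)\rangle=-\kappa\sin\varphi,\qquad \nu(t,\varphi)=\cos(a-\varphi)\,\nu(t,a)+\sin(a-\varphi)\,\eta(t,a).\tag{1}$$
If $t$ is a local maximum of the height $\langle\Gamma,n\rangle$ in a unit direction $n$, then $n=\nu(t,\varphi)$ for a unique $\varphi\in[0,\pi]$. We call $\varphi$ the *angle* of $n$ at $t$. The maximum is nondegenerate exactly when $0<\varphi<\pi$.

Since $\partial_\varphi\nu=-\eta$ and $\langle\partial_t\nu,T\rangle=\kappa\sin\varphi$, we have the following.

**Observation 1.** The map $\nu:S\times(0,\pi)\to\mathbb S^2$ is a local diffeomorphism. Along a graph $\varphi=\alpha(t)$, it sends the side of smaller $\varphi$ to the left of the image curve.

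The *boundary angle* $\alpha(t)\in(0,\pi)$ of a spanning surface is the angle of $n(t)$ at $t$. The inner conormal of the surface is $\eta(t,\alpha(t))$.

### 2.2 Support Functions

Let $X$ be a surface with an immersion $n:X\to\mathbb S^2$ and the pulled-back metric. For a smooth function $h$ on $X$, set
$$f_h=\nabla h+h\,n,\qquad A_h=\nabla^2h+hI,$$
where tangent planes are identified by $dn$. Then $df_h=A_h$. If $A_h>0$, the map $f_h$ is a positively curved immersion with outer normal $n$. Conversely, every such immersion $f$ equals $f_h$ for $h=\langle f,n\rangle$; see [15].

We call a function $H$ on $X$ *convex* if it is locally of the form $\max_{q\in Q}\langle q,n\rangle$ with $Q\subset\mathbb R^3$ compact. Such a function satisfies $H''+H\ge0$ along unit-speed geodesics, in the sense of distributions. In particular, $A_H\ge 0$ wherever $H$ is smooth. The next lemma is the usual averaging over rotations.

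**Lemma 2 (Smoothing).** *Let $X$ be compact, and let $H$ be convex on $X$ and smooth near $\partial X$. For every $\varepsilon>0$, there is a smooth $h$ with $A_h>0$ that equals $H+\varepsilon$ near $\partial X$.*

*Proof.* Choose a cutoff $\chi$ that equals $1$ near $\partial X$ and is supported where $H$ is smooth. A rotation $R$ close to the identity acts near $\operatorname{supp}(1-\chi)$ through local inverses of $n$. Let $H^\delta(x)$ be the average of $H(Rx)$ against a smooth probability density supported within $\delta$ of the identity in $SO(3)$. This function is smooth, and $A_{H^\delta}\ge0$ because it is locally an average of support functions. Set
$$h=\varepsilon+\chi H+(1-\chi)H^\delta .$$
Outside $\operatorname{supp}\chi$, we have $A_h\ge\varepsilon I$. On $\operatorname{supp}\chi$, the function $h$ tends to $H+\varepsilon$ in $C^2$ as $\delta\to0$. Hence $A_h>0$ for small $\delta$. ∎

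## 3 Decompositions of Space Curves

In this section, we define decompositions and attach an abstract surface to each of them. We then show that every spanning surface induces a decomposition.

### 3.1 Definition of a Decomposition

For compact $U\subset S$ and $n\in\mathbb S^2$, let $\operatorname{Max}(U,n)$ be the set of points at which $\langle\Gamma,n\rangle$ attains its maximum over $U$. A *peak* is a pair $(c,n)$ such that $c=\operatorname{Max}(U,n)\neq\emptyset$ for some compact neighborhood $U$ of $c$. We say that $U$ *isolates* the peak. A peak is *regular* if $c$ is a single nondegenerate maximum.

As $n'\to n$, the set $\operatorname{Max}(U,n')$ lies in any given neighborhood of $c$. So for $n'$ close enough to $n$, the pair $(\operatorname{Max}(U,n'),n')$ is a peak and does not depend on $U$. We call it the *continuation* of $(c,n)$ to $n'$.

**Definition 3 (Decomposition).** A *facet* is a non-regular peak $(c,n)$ such that, for every $t\in c$, the angle of $n$ at $t$ is less than $\pi$ and
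$$\langle\Gamma(s)-\Gamma(t),\,n\times T(t)\rangle>0\qquad\text{for all } s\in c\setminus\{t\}.\tag{2}$$
A *decomposition* of $\Gamma$ is a family $\mathcal P$ of facets such that:

- **(D1)** Each point of $S$ lies in exactly one facet of $\mathcal P$.
- **(D2)** For each $(c,n)\in\mathcal P$, every non-regular continuation to a direction sufficiently near $n$ belongs to $\mathcal P$.

The decomposition is *non-crossing* if no two points of one facet alternate on $S$ with two points of another.

Condition (2) says that every chord of a facet leaves the curve to the left. For $t\in S$, we write $\theta(t)\in[0,\pi)$ for the angle at $t$ of the facet containing $t$. If $\theta(t)>0$, that facet has a second point, since it is not regular.

### 3.2 The Surface of a Decomposition

Let $\mathcal P$ be a decomposition. Start with the set $\{(t,\varphi):\theta(t)\le\varphi<\pi\}$. For each facet $(c,n)\in\mathcal P$, collapse $\tilde c=\{(t,\theta(t)):t\in c\}$ to a point. Call the quotient $X$. The map $\nu$ descends to a map $n:X\to\mathbb S^2$. For $x\in X$, let $c_x$ be the set of $t$-coordinates of its representatives.

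**Lemma 4 (Gluing).** *The function $\theta$ is continuous, and lying in a common facet of $\mathcal P$ is a closed relation on $S$. The space $X$ is a surface and $n$ is a local homeomorphism. Each $(c_x,n(x))$ is a peak, and $(c_y,n(y))$ is its continuation for all $y$ near $x$.*

*Proof.* Let $U$ isolate $(c,n_0)\in\mathcal P$. For $t$ in the interior of $U$, define
$$I(t)=\{\varphi\in[0,\pi]:t\in\operatorname{Max}(U,\nu(t,\varphi))\}.$$
Fix $t_0\in c$ and let $a=\theta(t_0)$. We first note that $\min I(t_0)=a$. This is clear if $a=0$. Otherwise $c$ has a second point, which by (1) and (2) is higher than $t_0$ in every direction $\nu(t_0,\varphi)$ with $0\le\varphi<a$.

Write $\psi_\varphi(s)=\langle\Gamma(s)-\Gamma(t_0),\nu(t_0,\varphi)\rangle$ and fix $b_1\in(a,\pi)$. The function $\psi_{b_1}$ is negative on a punctured neighborhood of $t_0$. By (2), it is also negative on $c\setminus\{t_0\}$. Hence it is negative on $U_1\setminus\{t_0\}$ for some open $U_1\supset c$. Moreover, $\psi_a\le0$ on $U$, and $\psi_a<0$ on the compact set $U\setminus U_1$. So $\psi_a+\delta\psi_{b_1}<0$ on $U\setminus\{t_0\}$ for small $\delta>0$. In other words,
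$$\operatorname{Max}(U,\nu(t_0,b))=\{t_0\}\quad\text{for all $b>a$ close to $a$.}$$

This maximum is nondegenerate, so $\operatorname{Max}(U,\nu(t,b))=\{t\}$ for $t$ near $t_0$. Thus $\mu(t)=\min I(t)\le b$. The condition $\varphi\in I(t)$ is closed and $b$ is arbitrarily close to $a$, so $\mu(t)\to a$ as $t\to t_0$. The continuation of $(c,n_0)$ to $\nu(t,\mu(t))$ contains $t$. It is not regular, since otherwise $I(t)$ would contain smaller angles. By (D2) and (D1), it is the facet of $\mathcal P$ through $t$. Hence $\theta=\mu$ near $t_0$, and $\theta$ is continuous at $t_0$.

For $\theta(t)<\varphi<b$, the vector $\nu(t,\varphi)$ is a positive combination of $\nu(t,\theta(t))$ and $\nu(t,b)$. So its only maximizer on $U$ is $t$. Letting $t_0$ range over $c$, we obtain an open neighborhood $W$ of $\tilde c$ in $S\times[0,\pi)$ on which $\operatorname{Max}(U,\nu(t,\varphi))$

- does not contain $t$ if $\varphi<\theta(t)$,
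- is the facet of $\mathcal P$ through $t$ if $\varphi=\theta(t)$, and
- equals $\{t\}$ if $\varphi>\theta(t)$.

For a small closed disk $V$ about $n_0$, consider the compact set
$$Y_V=\{(t,\varphi)\in U\times[0,\pi]:\nu(t,\varphi)\in V,\ t\in\operatorname{Max}(U,\nu(t,\varphi))\}.$$
It decreases to $\tilde c$ as $V$ shrinks, so we may assume that $Y_V\subset W$. Then $Y_V=W\cap\{\varphi\ge\theta\}\cap\nu^{-1}(V)$, which is a neighborhood of $\tilde c$ in $\{\varphi\ge\theta\}$. The map $\nu$ sends $Y_V$ onto $V$, and its fibers are exactly the equivalence classes that meet $Y_V$.

Thus $\tilde c$ has arbitrarily small saturated neighborhoods. It follows that the relation is closed and that $X$ is Hausdorff. It also follows that $n$ maps a neighborhood of the collapsed point homeomorphically onto $V$, with $c_y=\operatorname{Max}(U,n(y))$ there. At points with $\varphi>\theta(t)$, the claims follow from Observation 1 and the stability of a nondegenerate maximum. ∎

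We give $X$ the smooth structure and the orientation pulled back by $n$. By Lemma 4, the function
$$H(x)=\langle\Gamma(t),n(x)\rangle,\qquad t\in c_x,$$
is convex. Where $\varphi>\theta(t)$, it is smooth and $f_H(t,\varphi)=\Gamma(t)$.

For a smooth function $\alpha$ with $\theta<\alpha<\pi$, let $X_\alpha\subset X$ be the part where $\varphi\le\alpha(t)$. This is a compact connected surface whose boundary we identify with $S$. Its genus does not depend on $\alpha$, and we call it the *genus* of $\mathcal P$. The *fan* of $t$ is the geodesic $\{t\}\times[\theta(t),\alpha(t)]$. The fans have length less than $\pi$ and cover $X_\alpha$.

**Lemma 5 (Disks).** *The surface $X_\alpha$ is a disk if and only if $\mathcal P$ is non-crossing.*

*Proof.* The fans of two points in one facet form an arc joining these points. Different facets give disjoint arcs, and disjoint arcs in a disk cannot have alternating endpoints.

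Conversely, let $\mathcal P$ be non-crossing. Place the annulus $\{\theta\le\varphi\le\alpha\}$ outside the unit disk, with $\{\varphi=\theta\}$ on the unit circle. The convex hulls of the sets $\tilde c$ are disjoint. Since the relation in Lemma 4 is closed, these hulls and the remaining points form an upper semicontinuous partition of the sphere into non-separating continua. By Moore's theorem [13], the quotient by such a partition is a sphere. It contains $X_\alpha$, which is therefore planar with one boundary component. ∎

### 3.3 Maximal Caps

Let $f:M\to\mathbb R^3$ be a spanning surface with boundary angle $\alpha$. Attach an open collar to $M$, and extend $f$ to a positively curved immersion of the resulting connected noncompact surface $M'$. For $x\in M$, let $g_x=\langle f,n(x)\rangle$ on $M'$. Every critical point of $g_x$ is a nondegenerate maximum or minimum.

Let $\lambda(x)$ be the supremum of the levels $a\le g_x(x)$ for which the component of $\{g_x\ge a\}$ containing $x$ meets $S$. The *cap* $C_x$ is that component for $a=\lambda(x)$. Its *contact set* is $c_x=C_x\cap S$. For $x\in S$, both sets equal $\{x\}$. The next two lemmas are smooth forms of facts about caps from [8]; we prove the statements that we need.

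**Lemma 6 (Caps).**

1. *If $x\notin S$, then $C_x\subset M$ is a smooth closed disk in which $x$ is the only critical point of $g_x$, and $\emptyset\ne c_x\subset\partial C_x$. The curve $f|_{\partial C_x}$ is a simple, strictly convex plane curve, counterclockwise as seen from $n(x)$.*
2. *Each $(c_x,n(x))$ is a peak, and $(c_y,n(y))$ is its continuation for all $y\in M$ near $x$.*

*Proof.* Write $g=g_x$ and $\lambda=\lambda(x)$, and suppose that $x\notin S$. Then $\lambda<g(x)$. The component $O$ of $\{g>\lambda\}$ containing $x$ misses $S$, so $\overline O$ is a compact subset of $M$. Under the upward gradient flow, every point of $O$, apart from finitely many minima, tends to a maximum in $O$. The basins are open and their union is connected. So $x$ is the only maximum in $O$, and clearly no point of $\overline O\setminus O$ is a maximum.

Suppose that $z\in\overline O$ is a minimum. A punctured neighborhood of $z$ lies in $O$. The flow carries a small level circle about $z$ injectively into, and hence onto, a small level circle about $x$. This produces a sphere in $M'$, which is impossible.

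So $x$ is the only critical point in $\overline O$, and $\overline O=C_x$ is a disk. For small $\delta>0$, the component $\hat C$ of $\{g\ge\lambda-\delta\}$ containing $x$ is a slightly larger disk with no further critical point. These disks meet $S$ and shrink to $C_x$, so $c_x\neq\emptyset$.

The level circles in $C_x$ map to plane curves with nowhere vanishing curvature. Near $x$ they are counterclockwise ovals. Hence all of them have positive curvature and turning number one. This proves Part 1.

For Part 2, note that $\hat C$ also exists when $x\in S$. Let $U=\hat C\cap S$, a compact neighborhood of $c_x$ in $S$. For $y$ near $x$, the only critical point of $g_y$ in $\hat C$ is $y$, and
$$\max_{\partial\hat C}g_y<\lambda-\delta/2<\max_Ug_y .$$
For $a>\lambda-\delta/2$, every component of $\hat C\cap\{g_y\ge a\}$ is therefore a component of $\{g_y\ge a\}$ and contains a critical point. So there is at most one such component. It follows that $\lambda(y)=\max_Ug_y$ and $c_y=\operatorname{Max}(U,n(y))$. ∎

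**Lemma 7 (Induced Decomposition).** *The non-regular peaks $(c_x,n(x))$ form a decomposition $\mathcal P(f)$ with $\theta<\alpha$. There is a diffeomorphism from $M$ to the corresponding surface $X_\alpha$ that is the identity on $S$ and preserves the map $n$ and the sets $c_x$.*

*Proof.* By Lemma 6, the set $Y=\{(x,t):t\in c_x\}$ is compact. Map $(x,t)$ to $(t,\varphi)$, where $\varphi$ is the angle of $n(x)$ at $t$. This map is continuous. It is injective, because $(t,\varphi)$ determines $g_x$ and $\lambda(x)=g_x(t)$, hence $C_x$, and hence $x$.

Let $x\notin S$, and let $n(x)$ have angle $a$ at $t\in c_x$. Since $C_x\subset M$, the two boundaries are tangent at $t$ and have the same inner side. So $g_x$ has positive derivative along the inner conormal of $M$. By (1), this derivative is $\sin(\alpha(t)-a)$, so $a<\alpha(t)$. By the convexity in Lemma 6,
$$\langle f(y)-\Gamma(t),\eta(t,a)\rangle>0\qquad\text{for } y\in\partial C_x\setminus\{t\}.\tag{3}$$
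Thus every non-regular peak $(c_x,n(x))$ is a facet.

Now let $a<\varphi<\alpha(t)$, and set $\psi=\langle f-\Gamma(t),\nu(t,\varphi)\rangle$. By (1) and (3), $\psi$ is negative on $\partial C_x\setminus\{t\}$. At $t$ it vanishes and has positive inward derivative. The component of $\{\psi>0\}$ adjacent to $t$ therefore lies in the interior of $C_x$, and its closure meets $S$ only at $t$. This closure is the cap of its highest point. Hence $(t,\varphi)$ is in the image of $Y$, and its peak is regular.

It follows that the angles occurring at $t$ form a closed interval $[\theta(t),\alpha(t)]$, and that all angles above $\theta(t)$ give regular peaks. The peak at $\theta(t)$ is not regular. Otherwise, Lemma 6 would continue it to smaller angles; if the corresponding point lies on $S$, Observation 1 shows that these directions are attained inside $M$. This proves $\theta<\alpha$ and (D1). Non-regular peaks occur only at interior points, where $n$ is an open map, so Lemma 6 also gives (D2).

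Finally, $Y$ is homeomorphic to $\{\theta\le\varphi\le\alpha\}$, and the surjection $Y\to M$ collapses exactly the sets $\tilde c$. The resulting homeomorphism $X_\alpha\to M$ commutes with $n$, so it is a diffeomorphism. ∎

**Lemma 8 (Invariance).** *Equivalent spanning surfaces induce the same decomposition.*

*Proof.* Let $f_u$ be a smooth family of spanning surfaces, extended smoothly to $M'$, and fix $f=f_{u_0}$. The points $x$ whose peaks are non-regular form a compact set in the interior of $M$. For such an $x$, take $\hat C$ and $U$ as in the proof of Lemma 6.

For $y$ near $x$ and $u$ near $u_0$, the function $\langle f_u,n(y)\rangle$ is $C^2$-close to $g_x$ on $\hat C$. It has a single critical point there, which is a maximum in the interior of $M$. By the argument for Part 2 of Lemma 6, the contact set of this point for $f_u$ is $\operatorname{Max}(U,n(y))=c_y$. By compactness, $\mathcal P(f)\subset\mathcal P(f_u)$ for all $u$ near $u_0$, and (D1) forces equality. So $\mathcal P(f_u)$ is locally constant in $u$. ∎

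## 4 Construction of a Spanning Surface

In this section, we turn a decomposition into a spanning surface and prove the main theorem. We then make the criterion effective.

### 4.1 Inflating a Decomposition

Fix a decomposition $\mathcal P$. For smooth $\alpha$ with $\theta<\alpha<\pi$, let
$$\mathcal F_\alpha=\{h\in C^\infty(X_\alpha):A_h>0\text{ and }f_h=\Gamma\text{ on }S\}.$$
This set is convex. For $h\in\mathcal F_\alpha$, the map $f_h$ is a spanning surface; its orientation is correct by Observation 1.

Applying Lemma 2 directly to $H$ would move the boundary outward by $\varepsilon$. We compensate by moving the curve inward first.

**Lemma 9 (Inflation).** *The set $\mathcal F_\alpha$ is nonempty.*

*Proof.* By Lemma 4, we can cover $X_\alpha$ by the interiors of finitely many compact sets $V_i\subset X$, and choose compact sets $U_i\subset S$, such that
$$c_y=\operatorname{Max}(U_i,n(y))\subset\operatorname{int}U_i\qquad\text{for } y\in V_i.$$
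Call $V_i$ a *boundary chart* if $U_i$ is an arc on which $\langle\Gamma'',n(y)\rangle<0$ for all $y\in V_i$. We may assume that the interiors of the boundary charts cover $\partial X_\alpha$. Define
$$\Gamma_\varepsilon(t)=\Gamma(t)-\varepsilon\,\nu(t,\alpha(t)),\qquad H_\varepsilon(y)=\max_{t\in U_i}\langle\Gamma_\varepsilon(t),n(y)\rangle\quad(y\in V_i).$$

These local definitions agree for small $\varepsilon$. Indeed, for $y\in V_i\cap V_j$ and $t\in U_i\setminus\operatorname{int}U_j$, we have $\langle\Gamma(t),n(y)\rangle<H(y)$, with a uniform gap by compactness. So for small $\varepsilon$, both perturbed maxima are attained in $U_i\cap U_j$. Thus $H_\varepsilon$ is a well-defined convex function on $X_\alpha$.

In a boundary chart, for small $\varepsilon$, the function $\langle\Gamma_\varepsilon,n(y)\rangle$ has negative second derivative on $U_i$ and an interior maximum $t(y)$. Hence $t(y)$ and $H_\varepsilon$ are smooth, and $f_{H_\varepsilon}(y)=\Gamma_\varepsilon(t(y))$. At a boundary point $y=(t,\alpha(t))$, we have $\langle\Gamma_\varepsilon'(t),n(y)\rangle=0$, so $t(y)=t$.

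Lemma 2 now gives a smooth $h$ with $A_h>0$ and $h=H_\varepsilon+\varepsilon$ near the boundary. On the boundary, $f_h=\Gamma_\varepsilon+\varepsilon n=\Gamma$. ∎

**Lemma 10 (Recovering the Decomposition).** *If $h\in\mathcal F_\alpha$, then $\mathcal P(f_h)=\mathcal P$.*

*Proof.* Let $\mathcal P^*=\mathcal P(f_h)$, with angle function $\theta^*$. By Lemma 7, the surface $X_\alpha$ also carries the fans of $\mathcal P^*$ and the corresponding convex function $H^*$. Both fans of $t$ are lifts of the great circle $\nu(t,\cdot)$ that start at the boundary point $t$. So they agree as long as both are defined.

Along the $\mathcal P$-fan of $t$, consider $w=H^*-H=H^*-\langle\Gamma(t),n\rangle$. It vanishes near $\varphi=\alpha(t)$, and $w''+w$ is a nonnegative measure $\rho$. Since the fan is shorter than $\pi$,
$$w(\varphi)=\int_\varphi^{\alpha(t)}\sin(\sigma-\varphi)\,d\rho(\sigma)\ge0 .$$
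Thus $H^*\ge H$. Exchanging the two decompositions gives $H^*=H$.

Suppose that $\theta^*(t)<\theta(t)$, and let $x$ be the end of the $\mathcal P$-fan of $t$. Then $H=H^*$ is smooth at $x$. But $\theta(t)>0$, so the facet of $\mathcal P$ through $t$ has a second point $s$, and $\Gamma(s)\ne\Gamma(t)$ by (2). The functions $\langle\Gamma(s),n\rangle$ and $\langle\Gamma(t),n\rangle$ both touch $H$ from below at $x$, with different gradients. This is a contradiction.

By symmetry, $\theta^*=\theta$, so the fans coincide. In either decomposition, two points share a facet exactly when their fans end at the same point. Hence $\mathcal P^*=\mathcal P$. ∎

**Lemma 11 (Uniqueness).** *Two spanning surfaces that induce the same decomposition are equivalent.*

*Proof.* By Lemma 7, the surfaces are $f_{h_0}$ and $f_{h_1}$ with $h_i\in\mathcal F_{\alpha_i}$, for one and the same surface $X$. Let $\alpha_u=(1-u)\alpha_0+u\alpha_1$.

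Fix $v\in[0,1]$ and $h\in\mathcal F_{\alpha_v}$, which exists by Lemma 9. The boundary condition says that $h$ and $H$ have the same value and gradient along $\partial X_{\alpha_v}$. So in a collar, $h=H+(\alpha_v(t)-\varphi)^2q(t,\varphi)$ with $q$ smooth. Extend $q$ across the boundary. Take a cutoff $\chi$ supported in this two-sided collar and equal to $1$ near $\partial X_{\alpha_v}$, and replace $h$ in the collar by
$$H+\bigl(\alpha_v+\chi\,(\alpha_u-\alpha_v)-\varphi\bigr)^2q .$$
For $u$ near $v$, this gives an element of $\mathcal F_{\alpha_u}$ that depends smoothly on $u$.

Each $\mathcal F_{\alpha_u}$ is convex. A partition of unity in $u$ therefore combines these local families into a smooth family $h_u\in\mathcal F_{\alpha_u}$ from $h_0$ to $h_1$. We compose $f_{h_u}$ with diffeomorphisms $X_{\alpha_0}\to X_{\alpha_u}$ that slide along the fans in a collar. This is the required deformation. ∎

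### 4.2 Main Theorem

**Theorem 12 (Main Theorem).** *Let $\Gamma$ be a smooth closed curve in $\mathbb R^3$ with nowhere vanishing curvature. Then:*

- *The map $f\mapsto\mathcal P(f)$ is a genus-preserving bijection from the equivalence classes of spanning surfaces of $\Gamma$ to the decompositions of $\Gamma$.*
- *The curve bounds an immersed surface of positive curvature if and only if, for one of its two orientations, it has a decomposition.*
- *The curve bounds an immersed disk of positive curvature if and only if, for one of its two orientations, it has a non-crossing decomposition.*

*Proof.* The map is well defined and preserves genus by Lemmas 7 and 8. It is surjective by Lemmas 9 and 10, and injective by Lemma 11. This gives the first two statements. The third follows from Lemma 5. ∎

### 4.3 Normal Curves

The *order of contact* of a plane with $\Gamma$ at $t$ is the order of vanishing at $t$ of the signed distance to the plane. We call $\Gamma$ *normal* if $\kappa>0$ and the following hold:

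- For every plane, the orders of contact $m_i$ at its points of tangency satisfy $\sum(m_i-1)\le3$.
- No plane is tangent at three collinear points.

Prescribing the orders at $j$ points imposes $\sum m_i$ independent conditions on the multijet of $\Gamma$, while the points and the plane supply only $j+3$ parameters. Collinearity is a further condition. So normal curves are residual by the multijet transversality theorem [10].

A local maximum has even order of contact. Hence a normal curve has three kinds of facets, which also appear on generic convex hulls [16]:

- A *tip* is a single point with $\tau=0$, $\tau'<0$ and $n=B$.
- A *ruling* consists of two nondegenerate maxima.
- A *triangle* consists of three nondegenerate maxima.

Each side of a triangle is itself a ruling. We order the corners of a triangle counterclockwise as seen from $n$.

**Lemma 13 (Local Models).** *A normal curve has finitely many tips and triangles. The non-regular continuations of a facet, other than the facet itself, are as follows.*

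1. *For a ruling $\{s,t\}$, they are the nearby rulings. These form a smooth arc through $\{s,t\}$, along which $s$ and $t$ move in opposite directions.*
2. *For a triangle, they form three half-open arcs of rulings. The arc at a counterclockwise side $(s,t)$ leaves that side with $s$ increasing and $t$ decreasing.*
3. *For a tip, they form one half-open arc of rulings whose endpoints converge to the tip.*

*Proof.* Near a nondegenerate critical point $s$ of a height function, the critical value is a smooth function $H_s(n)$. Its gradient is the projection of $\Gamma(s)$ to $n^\perp$.

For a ruling, the gradient of $H_t-H_s$ is $d=\Gamma(t)-\Gamma(s)\neq0$. So $\{H_s=H_t\}$ is a smooth arc with velocity $\dot n\perp d$. Choose $\dot n$ pointing to the right of $d$. Differentiating $\langle T(s),n\rangle=0$ gives
$$\dot s\,\langle\Gamma''(s),n\rangle=-\langle T(s),\dot n\rangle,$$
and likewise for $t$. By (2), $T(s)$ points to the right of $d$ and $T(t)$ to the left. Hence $\dot s>0>\dot t$. Condition (2) is open along the arc, which proves Part 1.

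If $(s,t)$ is a counterclockwise side of a triangle with third corner $r$, then $\Gamma(r)$ lies to the left of that side. The derivative of $H_r-H_s$ along the arc is $\langle\Gamma(r)-\Gamma(s),\dot n\rangle<0$. So the third maximum is lower when $s$ increases and higher when $s$ decreases. This proves Part 2.

At a tip, use Frenet coordinates to write a short arc of $\Gamma$ as $(x,y(x),z(x))$. Then $y''>0$, and $\zeta=z''/y''$ has a nondegenerate maximum $\zeta(0)=0$. Heights in directions near $B$ are positive multiples of $w_p(x)-qx$, where $w_p=z-py$ and $p,q$ are small. We have $w_p''=y''(\zeta-p)$.

For $p\ge0$, the function $w_p$ is strictly concave. For small $p<0$, it is not concave and has exactly two inflection points. Its least concave majorant then has an affine piece. Every such piece shrinks to $0$ as $p\to0$, because $w_0$ is strictly concave, so it is tangent to $w_p$ at both ends. By Rolle's theorem, it contains both inflection points in its interior. Hence the piece is unique, it depends continuously on $p$, and its ends are nondegenerate maxima. They satisfy (2) because $y$ is strictly convex. The only degenerate maximum nearby is the tip, since zeros of $\tau$ are simple. This proves Part 3, and it also shows that the tips are finite in number.

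Finally, suppose that infinitely many triangles exist, and pass to a convergent sequence. If corners merge, the limit plane has orders of contact at least $(4,2)$ or $(6)$, contrary to normality. So the limit plane has three nondegenerate, non-collinear points of tangency. There the gradients of $H_r-H_s$ and $H_t-H_s$ are independent, so the solution of $H_r=H_s=H_t$ is isolated. This is a contradiction. ∎

**Theorem 14 (Finite Candidate Set).** *A decomposition of a normal curve is determined by the tips and triangles that it contains. If it has genus $g$, $k$ tips and $m$ triangles, then*
$$k-m=2-4g .$$

*Proof.* By Lemmas 4 and 13, the collapsed facets form a finite connected graph $G\subset X_\alpha$. Tips have degree one, triangles have degree three, and the edges are arcs of rulings. The fans give a deformation retraction of $X_\alpha$ onto $G$. Hence $1-2g=\chi(G)=(k-m)/2$. In particular, $G$ has a vertex. Each edge is recovered by following the arc of rulings from a vertex until it first reaches a tip or triangle of the decomposition. ∎

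For $g=0$, this recovers the generic case of Ghomi's Bose-type formula and of his four-vertex theorem [8].

### 4.4 Algorithm

Let $\Gamma$ be normal. To *shrink* an ordered ruling $(s,t)$ is to follow its arc of rulings with $s$ increasing and $t$ decreasing. We say that $(s,t)$ *splits at $r$* if $r$ lies on the positively oriented arc from $s$ to $t$, and $(s,r,t)$ is a counterclockwise triangle.

Let $\operatorname{next}(s,t)$ be the first tip, or ordered side of a triangle, that shrinking reaches after leaving $(s,t)$. It is undefined if there is none. Define
$$R(s,t)=\begin{cases}
\text{false} & \text{if } \operatorname{next}(s,t)\text{ is undefined},\\
\text{true} & \text{if } \operatorname{next}(s,t)\text{ is a tip},\\
R(s',t')\vee\bigl(R(s',r)\wedge R(r,t')\bigr) & \text{if } \operatorname{next}(s,t)=(s',t')\text{ splits at } r,\\
R(s',t') & \text{if } \operatorname{next}(s,t)=(s',t')\text{ does not split}.
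\end{cases}$$
The point $r$ is unique by normality. The recursion terminates, because the arcs strictly decrease and there are finitely many sides.

**Theorem 15 (Disk Test).** *A normal curve has a spanning disk if and only if $R(s,t)\wedge R(t,s)$ holds for some ruling $\{s,t\}$. It suffices to test one ruling sufficiently near each tip. Given the values of $\operatorname{next}$, the test takes time linear in the number of tips and triangles.*

*Proof.* Suppose that $R(s,t)$ and $R(t,s)$ hold, and follow successful branches of the recursion. Collect the tips reached, the triangles at which we split, and the rulings traversed other than the sides of these triangles. These facets partition $S$ without crossings. They satisfy (D2) by Lemma 13. So a spanning disk exists by Theorem 12.

Conversely, let $\mathcal P$ be non-crossing. We claim that $R$ holds for every ordered ruling of $\mathcal P$ and for every counterclockwise side of a triangle of $\mathcal P$. Shrinking follows an edge of $G$, possibly past sides of unused triangles, until the edge ends. If it ends at a tip, the claim holds. Otherwise it ends at a side $(s',t')$ of a triangle of $\mathcal P$ with third corner $r$. By Lemma 13, the side $(t',s')$ is counterclockwise. Moreover, $r$ lies between $s'$ and $t'$, since otherwise the triangle would cross the rulings just traversed. So $(s',t')$ splits at $r$. The claim follows by induction on the number of triangles inside the arc.

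By Theorem 14, $\mathcal P$ contains a tip. It then contains the whole arc of rulings from this tip up to the first side of a triangle or other tip, and any of these rulings passes the test. With stored values, $R$ is evaluated at most six times per triangle and twice per tip. ∎

For analytic curves, no genericity is needed.

**Theorem 16 (Analytic Curves).** *A real-analytic closed curve has finitely many equivalence classes of spanning surfaces. If its coordinates are trigonometric polynomials with rational coefficients, then the number of classes, and the number of classes of disks, are computable.*

*Proof.* If $\kappa$ vanishes somewhere, there is no spanning surface. If $\Gamma$ is planar, then (2) forces $\theta=0$, so the only candidate is the single facet $(S,B)$.

Otherwise, let $Z$ be the set of triples $(t,\varphi,s)$ with $0\le\varphi<\pi$ such that
$$\nu(t,\varphi)\perp T(s),\qquad \nu(t,\varphi)\perp\Gamma(s)-\Gamma(t),\qquad \langle\Gamma(s)-\Gamma(t),\eta(t,\varphi)\rangle>0 .$$
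This set is definable in the o-minimal structure $\mathbb R_{\mathrm{an}}$ [5]. For fixed $t$, the values of $\varphi$ that occur are critical values of the polar angle of $\Gamma(s)$ about the tangent line at $t$. They form a definable set of measure zero, so they are finite in number. Each plane meets $\Gamma$ at finitely many parameters. Thus $Z$ has finite fibers over $S$.

Take a cylindrical cell decomposition adapted to $Z$ and to the finitely many zeros of $\tau$. A decomposition $\mathcal P$ of $\Gamma$ is determined by the set
$$E=\{(t,\theta(t),s):s\ne t\text{ lie in a common facet of }\mathcal P\}\subset Z .$$
We claim that $E$ is a union of cells. Over the finitely many points of the base partition of $S$, all cells of $Z$ are points.

Over an open interval $J$ of the base partition, no facet is a singleton, since $\tau\neq0$. So the graph of the continuous function $\theta$ lies in the projection of $Z$. That projection is a finite disjoint union of continuous graphs, so $\theta$ is one of them. Each cell of $Z$ above it is given by a continuous function $s(t)$. The set of $t\in J$ for which $s(t)$ and $t$ share a facet is closed by Lemma 4. It is also open. Indeed, near such a parameter the facet through $t$ is $\operatorname{Max}(U,\nu(t,\theta(t)))$ for a fixed isolating set $U$, and $s(t)\in U$ has the same height as $t$. This proves the claim, and finiteness follows.

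For a trigonometric polynomial curve, we use a rational parameter on $S$ and the coordinate $\cos\varphi$. Then $Z$ is semialgebraic, and its cells can be computed [2]. Isolating sets may be taken to be closed metric neighborhoods. So for each of the finitely many unions of cells, the conditions of Definition 3 are first-order sentences over the reals, and these are decidable [2]. The same holds for the two special cases above. We conclude by Theorem 12. ∎

## 5 Conclusions

We have shown that the positively curved surfaces spanning a closed space curve are classified by decompositions of the curve into facets. The criterion applies to every smooth curve, and it is finite for normal curves and for analytic curves.

Our results do not determine when a class contains an embedded surface, or which metrics occur in a class. The second question is the remaining part of Yau's problem. We also do not know the complexity of finding a decomposition of arbitrary genus from the tips and triangles of a normal curve.

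## Appendix A: Examples

**Example 17.** Let $\Gamma(t)=(\cos t,\sin t,\cos 2t)$. A plane meets this curve at most four times, counted with multiplicity. So the curve is normal and has no triangles. Its torsion has the sign of $\sin2t$, so the tips are $\pm\pi/2$. They are joined by the rulings $\{t,\pi-t\}$, which lie on the cylinder $z=1-2y^2$. By Theorem 14, this is the only decomposition. By symmetry, the reversed curve also has exactly one. Hence $\Gamma$ bounds exactly two positively curved surfaces up to deformation, and both are disks.

**Example 18.** Let $\Gamma$ be a curve in the unit sphere, possibly with self-intersections. Define $\alpha(t)\in(0,\pi)$ by $\nu(t,\alpha(t))=\Gamma(t)$.

Every decomposition satisfies $\theta<\alpha$. This is clear where $\theta(t)=0$. Elsewhere, the facet through $t$ has a second point $s$, and $\Gamma(s)-\Gamma(t)=aT(t)+b\,\eta(t,\theta(t))$ with $b>0$. Then
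$$b\sin(\theta(t)-\alpha(t))=\langle\Gamma(s)-\Gamma(t),\Gamma(t)\rangle<0 .$$
So $X_\alpha$ is defined, and the constant function $h=1$ belongs to $\mathcal F_\alpha$, with $f_h=n$. Conversely, by Lemma 7, every immersion into the sphere that spans $\Gamma$ is of this form.

Thus each class of spanning surfaces contains exactly one immersion into the sphere, up to reparametrization. In particular, a spherical curve bounds a positively curved disk in space if and only if it is self-overlapping in the sphere.

## Appendix B: An Application

Guan and Spruck [11, Theorem 1.1] prove the following; see also [19]. Let $K>0$, and suppose that a smooth embedded closed curve bounds a smooth compact immersed surface whose Gauss curvature is at least $K$. Then the curve bounds a homeomorphic immersed surface of constant curvature $K$ that is smooth up to the boundary. Theorem 12 replaces their hypothesis by a condition on the curve alone.

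**Corollary 19 (Constant Curvature).** *For a smooth Jordan curve $\Gamma$ in $\mathbb R^3$ and an integer $g\ge0$, the following are equivalent:*

1. *For some $K>0$, the curve bounds a smooth compact immersed surface of genus $g$ and constant curvature $K$.*
2. *It does so for all sufficiently small $K>0$.*
3. *Its curvature never vanishes and, for one of its two orientations, it has a decomposition of genus $g$.*

*Proof.* The first statement implies the third by Theorem 12. The third gives a spanning surface of genus $g$, whose curvature has a positive minimum, so the cited theorem gives the second. The second clearly implies the first. ∎
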